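\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem*{example}{Example}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[The Frankel conjecture for Hermitian manifolds]{The Frankel conjecture for Hermitian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact Hermitian manifold whose Levi-Civita connection has positive bisectional curvature is biholomorphic to complex projective space. The same holds for the Strominger--Bismut connection, and in fact for an arbitrary Hermitian connection. The manifold is not assumed to be K\"ahlerian. This extends the theorems of Mori and Siu--Yau, which cover the Chern connection.
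\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and statement of results}\label{intro}

On a Hermitian manifold $(M^n,g)$ that is not K\"ahler, each curvature condition comes in three versions, according to whether one uses the Levi-Civita connection $\nabla$, the Chern connection $\nabla^c$, or the Strominger--Bismut connection $\nabla^b$. The compact flat spaces are now known in all three cases. They were determined by Boothby \cite{Boothby} for $\nabla^c$, by Wang, Yang, and Zheng \cite{WYZ} for $\nabla^b$, and recently by Wang, Yau, and Zheng \cite{WYauZ} for $\nabla$. In the last case they are finitely covered by complex tori or by the non-K\"ahlerian {\em affine BSV tori}.

After the flat spaces, one wants to know the positively curved ones. Let $D$ be a metric connection with curvature $R^D(X,Y)=[D_X,D_Y]-D_{[X,Y]}$, and extend $g$ complex bilinearly. The {\em bisectional curvature} of $D$ is
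$$ R^D_{X\bar XY\bar Y}=g\big(R^D(X,\overline X)Y,\overline Y\big), \qquad X,Y\in T^{1,0}_pM. $$
It is called positive if this number is positive for all nonzero $X$ and $Y$. In real terms, this says that $g(R^D(x,Jx)Jy,y)>0$ for all nonzero $x$ and $y$.

Frankel conjectured that a compact K\"ahler manifold with positive bisectional curvature is biholomorphic to $\PP^n$. This was proved by Siu and Yau \cite{SiuYau} and by Mori \cite{Mori}. Mori only needs the tangent bundle to be ample, so his theorem also settles the Hermitian problem for $\nabla^c$. Ustinovskiy \cite{Ust} extended that case to quasi-positive curvature. The curvatures of $\nabla$ and $\nabla^b$ differ from that of $\nabla^c$ by terms involving the derivative of the torsion; see Yang and Zheng \cite{YangZ}. Their positivity provides neither an ample bundle nor a K\"ahler metric, and these theorems do not apply. The purpose of this article is to solve the problem for these two connections.

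We call a metric connection $D$ {\em admissible} if $D_XY$ is of type $(1,0)$ whenever the vector fields $X$ and $Y$ are both of type $(1,0)$. Every Hermitian connection, meaning one with $Dg=0$ and $DJ=0$, is admissible. So is the Levi-Civita connection, because $J$ is integrable. Throughout, manifolds are connected and $n\geq 2$.

\begin{theorem}\label{thm1}
Let $(M^n,g)$ be a compact Hermitian manifold. If some admissible connection on $M$ has positive bisectional curvature, then $M$ is biholomorphic to $\PP^n$.
\end{theorem}

Nothing is assumed about the torsion, or about the $(2,0)$-part of the curvature. Affine combinations of admissible connections are admissible. So the theorem covers the Gauduchon connections $D^t=\frac{1+t}2\nabla^c+\frac{1-t}2\nabla^b$ and the whole family $D^t_s=(1-s)D^t+s\nabla$ of canonical metric connections of \cite{ZhaoZ}.

\begin{corollary}\label{cor2}
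A compact Hermitian manifold is biholomorphic to $\PP^n$ if its Levi-Civita connection, its Strominger--Bismut connection, or any one of the connections $D^t_s$ has positive bisectional curvature.
\end{corollary}

The metric itself need not be K\"ahler, since the hypothesis holds for every Hermitian metric that is $C^2$-close to the Fubini--Study metric.

For the Levi-Civita connection we can also allow one flat direction. Write $R$ for its curvature. The {\em $\ast$-Ricci curvature} in the direction $X$ is $\sum_iR_{X\bar Xe_i\bar e_i}$, where $e$ is a unitary frame. Denote by $Q^n\subset\PP^{n+1}$ the smooth quadric.

\begin{theorem}\label{thm3}
Let $(M^n,g)$ be a compact Hermitian manifold with positive $\ast$-Ricci curvature. Assume that for every nonzero $X\in T^{1,0}M$, the Hermitian form $Y\mapsto R_{X\bar XY\bar Y}$ on $X^{\perp}\subset T^{1,0}M$ is nonnegative, with kernel of dimension at most one. Then $M$ is biholomorphic to $\PP^n$ or $Q^n$. If these forms are all positive definite, then $M$ is biholomorphic to $\PP^n$.
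\end{theorem}

The symmetric metric on $Q^n$ satisfies the first set of hypotheses. We do not classify the manifolds whose bisectional curvature is merely nonnegative. For the Levi-Civita connection that class is larger than the one in Mok's K\"ahler theorem \cite{Mok}. It contains the affine BSV tori and, as we check in Section~\ref{sec:positive}, all rational homogeneous spaces.

Both theorems rest on a statement with no metric in it. We call a class in $H^2(M,{\mathbb R})$ a {\em taming class} if it contains a closed real $2$-form whose $(1,1)$-part is positive definite. Streets and Tian \cite{ST} asked whether a compact complex manifold with a taming class must be K\"ahlerian; we do not assume an answer. The {\em degree} of a curve $C\subset M$ will always mean $-K_M\cdot C$.

\begin{theorem}\label{thm4}
Let $M^n$ be a compact complex manifold such that $c_1(M)$ is a taming class. Then $M$ contains a rational curve of degree at most $n+1$. If every rational curve in $M$ has degree at least $n$, then $M$ is biholomorphic to $\PP^n$ or $Q^n$.
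\end{theorem}

For Fano manifolds, the first assertion is due to Mori \cite{Mori}. The second is then the theorem of Dedieu and H\"oring \cite{DH}, which builds on the work of Cho, Miyaoka, and Shepherd-Barron \cite{CMSB} and of Miyaoka \cite{Miyaoka}. Our task is to find a rational curve and to prove that $M$ is Fano, without a K\"ahler metric to start from.

Let us indicate where the ideas come from. The first step is that projecting $\nabla$ onto $T^{1,0}M$ increases its bisectional curvature. This is the twistor positivity behind LeBrun's theorem on the round $6$-sphere \cite{LeBrun} and its extensions \cite{BMGR,BH}. It also drives the flat classification in \cite{WYauZ}. As in that paper, the resulting connection is not compatible with the holomorphic structure of the tangent bundle, so we use it only to extract topological information.

To find a rational curve we study the second variation of extremal holomorphic discs along frames that are unitary on the boundary. This technique, together with the use of dilations to obtain boundary regularity, comes from the proof in \cite{OAI} of Kobayashi's ampleness conjecture for K\"ahler manifolds. The disc method is developed further by Li, Sun, Wang, and Zhou \cite{LSWZ}, and we claim no novelty for it. We apply it to discs of least area with a prescribed derivative at the center. This leads to a differential inequality in which the torsion terms are harmless. We also use the following result, proved in \cite[Theorem 9.4]{LSWZ} and by Qin and Tian in \cite[Theorem A]{QinTian}.

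\begin{theorem}[\cite{LSWZ,QinTian}]\label{thm5}
Let $M$ be a compact complex manifold. If every holomorphic map $\CC\to M$ is constant, then $K_M$ is ample.
\end{theorem}

Section~\ref{sec:positive} turns the curvature hypotheses into the hypotheses of Theorem~\ref{thm4}. Section~\ref{sec:curves} produces a rational curve. Section~\ref{sec:classification} proves Theorems~\ref{thm4}, \ref{thm1}, and~\ref{thm3}, in that order.

\vspace{0.3cm}

\section{Positive connections}\label{sec:positive}

Hermitian products are written $\langle\,,\rangle$ and are linear in the first variable. Let $E$ be a smooth Hermitian vector bundle over a complex manifold, and let $D$ be a unitary connection on $E$. For $X$ of type $(1,0)$, the endomorphism $R^D(X,\overline X)$ is Hermitian. We call $D$ {\em positive} if this endomorphism is positive definite for every $X\neq0$. No holomorphic structure on $E$ is involved.

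Let $F\subset E$ be a smooth subbundle. For a section $v$ of $F$, write $Dv=D^Fv+\sigma v$ with $D^Fv$ in $F$ and $\sigma v$ in $F^{\perp}$. Then $D^F$ is a unitary connection on $F$, and we denote its curvature by $R^F$. Differentiating $\langle \sigma_{\bar X}v,v\rangle=0$ gives
$$ \langle D_XD_{\bar X}v,v\rangle=\langle D^F_XD^F_{\bar X}v,v\rangle-|\sigma_{\bar X}v|^2, $$
and the same holds with $X$ and $\overline X$ interchanged. Hence we have the Gauss formula
\begin{equation}\label{eq:gauss}
\langle R^F(X,\overline X)v,v\rangle=\langle R^D(X,\overline X)v,v\rangle+|\sigma_{\bar X}v|^2-|\sigma_Xv|^2.
\end{equation}

Over a Riemann surface, the $(0,1)$-part of $D$ is always a holomorphic structure, and $D$ is its Chern connection.

\begin{lemma}\label{lemma1}
Let $D$ be a unitary connection on a bundle $E$ of rank $m$ over $\PP^1$, and write $(E,D^{0,1})\cong\bigoplus_{i=1}^m{\mathcal O}(a_i)$. Suppose that $R^D(\partial_z,\partial_{\bar z})$ is nonnegative everywhere and has rank at least $k$ at some point. Then all $a_i$ are nonnegative, and at least $k$ of them are positive. In particular, $\deg E\geq k$.
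\end{lemma}

\begin{proof}
Identify a holomorphic quotient bundle of $E$ with the orthogonal complement $F$ of its kernel. Then $\sigma_{\partial_z}=0$, so by \eqref{eq:gauss} the curvature of $F$ dominates the restriction to $F$ of the Hermitian form $R^D(\partial_z,\partial_{\bar z})$. Applied to each ${\mathcal O}(a_i)$, this gives $a_i\geq0$. Now apply it to the sum of all summands with $a_i=0$. This quotient has degree zero, so the nonnegative form $R^D(\partial_z,\partial_{\bar z})$ vanishes on $F$ at every point. Therefore $F$ has rank at most $m-k$.
\end{proof}

\begin{proposition}\label{prop1}
Let $D'$ be an admissible connection on a compact Hermitian manifold $(M^n,g)$, and let $D$ be its projection onto $T^{1,0}M$. Then
\begin{equation}\label{eq:increase}
\langle R^D(X,\overline X)Y,Y\rangle\geq R^{D'}_{X\bar XY\bar Y}.
\end{equation}
If $\sum_iR^{D'}_{X\bar Xe_i\bar e_i}>0$ for all $X\neq0$, then $c_1(M)$ is a taming class. If $D'$ has positive bisectional curvature, then in addition $D$ is positive and every rational curve in $M$ has degree at least $n$.
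\end{proposition}

\begin{proof}
Apply \eqref{eq:gauss} to $T^{1,0}M\subset TM\otimes\CC$. Admissibility says that $\sigma_X=0$, and \eqref{eq:increase} follows. The real $2$-form $\sqrt{-1}\tr R^D$ is closed and represents $2\pi c_1(M)$. Its $(1,1)$-part corresponds to the Hermitian form $X\mapsto\tr R^D(X,\overline X)$. This gives the second assertion. For the last one, let $f:\PP^1\to M$ be the normalization of a rational curve. The curvature of $f^{\ast}D$ is nonnegative, and it is positive definite wherever $df\neq0$. So Lemma~\ref{lemma1} applies with $k=n$.
\end{proof}

Because the Levi-Civita connection is torsion-free, it gives a better bound.

\begin{proposition}\label{prop2}
Let $(M^n,g)$ be a Hermitian manifold. Assume that for every nonzero $X\in T^{1,0}M$, the form $Y\mapsto R_{X\bar XY\bar Y}$ on $X^{\perp}$ is nonnegative and has rank at least $k$. Then every rational curve in $M$ has degree at least $k+2$.
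\end{proposition}

\begin{proof}
Let $f:\PP^1\to M$ be the normalization of the curve. The image of $df$ lies in a holomorphic line subbundle $L\subset f^{\ast}T^{1,0}M$, and $\deg L\geq2$. Let $F$ be the orthogonal complement of $L$ in $f^{\ast}T^{1,0}M$. We apply \eqref{eq:gauss} to $F$ as a subbundle of $f^{\ast}TM\otimes\CC$, equipped with the connection $f^{\ast}\nabla$.

Work near a point where $X=f_{\ast}\partial_z$ is not zero, and let $Y$ be a local section of $F$. Then $g(Y,X)=g(Y,\overline X)=0$. Since $\nabla_zY$ is of type $(1,0)$, the vector $\sigma_zY$ is a multiple of $X$, and
$$ |X|\,|\sigma_zY|=|g(\nabla_zY,\overline X)|=|g(Y,\nabla_z\overline X)|. $$
On the other hand, $\overline X$ lies in $F^{\perp}$. Taking the component of $\sigma_{\bar z}Y$ along it gives
$$ |X|\,|\sigma_{\bar z}Y|\geq|g(\nabla_{\bar z}Y,X)|=|g(Y,\nabla_{\bar z}X)|. $$
As $\nabla$ is torsion-free, $\nabla_z\overline X=\nabla_{\bar z}X$. Therefore $\langle R^F(\partial_z,\partial_{\bar z})Y,Y\rangle\geq R_{X\bar XY\bar Y}$. By continuity $R^F$ is also nonnegative at the zeros of $df$. Lemma~\ref{lemma1} gives $\deg F\geq k$, and the degree of the curve is $\deg L+\deg F$.
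\end{proof}

The following elementary example shows that some bound on the kernel is needed in Theorem~\ref{thm3}.

\begin{example}[{\bf Adjoint orbits}]
Every rational homogeneous space is the adjoint orbit of an element $\xi$ of a compact semisimple Lie algebra ${\mathfrak k}$. Give it the metric induced by an invariant inner product $(\,,)$ on ${\mathfrak k}$. The $(1,0)$-tangent space at $\xi$ is the sum ${\mathfrak n}$ of the positive eigenspaces of $-\sqrt{-1}\,\mathrm{ad}\,\xi$. It is an isotropic subalgebra, so the metric is Hermitian. The normal space is the centralizer of $\xi$, and the second fundamental form $\mathrm{II}([a,\xi],[b,\xi])$ is the normal component of $[a,[b,\xi]]$. This vanishes for $a,b\in{\mathfrak n}$. The Gauss equation therefore reads
$$ R_{X\bar XY\bar Y}=|\mathrm{II}(X,\overline Y)|^2\geq0. $$
The orbit lies in a sphere, so $(\mathrm{II}(X,\overline X),\xi)=-|X|^2$. Thus the $\ast$-Ricci curvature is positive.
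\end{example}

\vspace{0.3cm}

\section{Existence of rational curves}\label{sec:curves}

The goal of this section is the following.

\begin{proposition}\label{prop3}
Let $M^n$ be a compact complex manifold such that $c_1(M)$ is a taming class. Then $M$ contains a rational curve.
\end{proposition}

Fix a closed real $2$-form $\Omega\in2\pi c_1(M)$ whose $(1,1)$-part $\omega=\sqrt{-1}\sum h_{i\bar j}\,dz^i\wedge d\bar z^j$ is positive. In this section all norms refer to the Hermitian metric $h$. We write $\nabla^h$, $T$, and $R^h$ for its Chern connection, torsion, and curvature, and $\rho=-\sqrt{-1}\,\partial\bar\partial\log\det h$. From $d\Omega=0$ we get $\partial\omega=-\bar\partial\,\Omega^{2,0}$. Also, $\rho$ and $\Omega$ are cohomologous. Thus
\begin{equation}\label{eq:two}
\partial\bar\partial\omega=0,\qquad \rho=\Omega+d\zeta
\end{equation}
for some smooth real $1$-form $\zeta$.

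Let $\Delta$ be the unit disc, and $dS$ its Euclidean area element. For a holomorphic map $f:\Delta\to M$, put $f'=f_{\ast}\partial_z$ and
$$ A_r(f)=\frac1\pi\int_{|z|<r}|f'|^2\,dS=\frac1{2\pi}\int_{|z|<r}f^{\ast}\Omega,\qquad A(f)=A_1(f). $$
Denote by $[u]_r$ the mean value of a function $u$ on the circle $|z|=r$. For smooth $u$, Stokes' theorem gives
\begin{equation}\label{eq:green}
\frac1\pi\int_{|z|<r}u_{z\bar z}\,dS=\frac r2\,\frac{d}{dr}[u]_r,\qquad
\Big|\frac1\pi\int_{|z|<r}u_z\,dS\Big|\leq r\,[\,|u|\,]_r.
\end{equation}
For a holomorphic section $N$ of $f^{\ast}T^{1,0}M$, set
$$ q(N)=|\nabla^h_zN+T(N,f')|^2-R^h(N,\overline N,f',\overline{f'}). $$

\begin{lemma}\label{lemma2}
Let $F(z,t)$ be a holomorphic map with $F(z,0)=f(z)$ and $\partial_tF(z,0)=N(z)$. Then $\partial_t\partial_{\bar t}|\partial_zF|^2=q(N)$ at $t=0$. Moreover, every holomorphic section $N$ satisfies
\begin{equation}\label{eq:div}
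q(N)=\partial_z\partial_{\bar z}|N|^2+2\,\mathrm{Re}\,\partial_z\langle N,T(N,f')\rangle.
\end{equation}
\end{lemma}

\begin{proof}
Both $\partial_zF$ and $\partial_tF$ are holomorphic sections of $F^{\ast}T^{1,0}M$, and
$$ \nabla^h_t\partial_zF=\nabla^h_z\partial_tF+T(\partial_tF,\partial_zF). $$
So the first assertion is the Bochner formula for $\partial_zF$. The identity \eqref{eq:div} is local in $z$, and locally every $N$ comes from such a map $F$. The equation $\partial\bar\partial F^{\ast}\omega=0$ reads
$$ \partial_t\partial_{\bar t}|\partial_zF|^2+\partial_z\partial_{\bar z}|\partial_tF|^2=2\,\mathrm{Re}\,\partial_z\partial_{\bar t}\langle\partial_tF,\partial_zF\rangle. $$
Substituting
$$ \partial_{\bar t}\langle\partial_tF,\partial_zF\rangle=\langle\partial_tF,\nabla^h_t\partial_zF\rangle=\partial_{\bar z}|\partial_tF|^2+\langle\partial_tF,T(\partial_tF,\partial_zF)\rangle $$
and setting $t=0$, we obtain \eqref{eq:div}.
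\end{proof}

The next lemma is a variant of the frame construction in \cite{OAI}, and we follow the argument given there. Recall that functions in the Sobolev space $W^{1,3}(\Delta)$ are continuous on $\overline\Delta$ and form an algebra.

\begin{lemma}\label{lemma3}
Let $f:\overline\Delta\to M$ be of class $W^{1,3}$ and holomorphic on $\Delta$. Then $f^{\ast}T^{1,0}M$ has a frame $e$ over $\overline\Delta$ of class $W^{1,3}$ that is holomorphic on $\Delta$. Let $H$ be its Gram matrix, so that $|ev|^2=v^{\ast}Hv$ for $v\in\CC^n$. There is a holomorphic map $S:\Delta\to GL(n,\CC)$ such that
\begin{enumerate}
\item $S$ and $S^{-1}$ are bounded, and $S^{\ast}HS=I$ almost everywhere on $\partial\Delta$;
\item $\int_\Delta|S'|^2\,dS<\infty$;
\item $\tr(S^{\ast}HS)\leq2n$ at all points of $\Delta$ sufficiently close to $\partial\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
In a $W^{1,3}$ trivialization over $\overline\Delta$, the Dolbeault operator is $\bar\partial+a$ with $a\in L^3$. Extend $a$ by zero to $\CC$. On small discs, the equation $\bar\partial U+aU=0$ has invertible $W^{1,3}$ matrix solutions, by the Cauchy transform and the contraction principle. Two solutions differ by a holomorphic factor, so they define a holomorphic bundle on $\CC$. This bundle is trivial, and a global frame of it gives $e$.

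The matrix $H$ is continuous and positive definite on $\partial\Delta$. The factorization theorem of Wiener and Masani \cite{WM} gives a matrix $S$ satisfying (1).

For (2), let a subscript $\theta$ denote rotation of the variable by the angle $\theta$. On $\partial\Delta$ we have
$$ H(S_\theta-S)=(H-H_\theta)S_\theta+(H_\theta S_\theta-HS). $$
Since $HS=(S^{-1})^{\ast}$, the last bracket has only nonpositive Fourier modes, whereas $S_\theta-S$ has only positive ones. Pairing with $S_\theta-S$ in $L^2(\partial\Delta)$ therefore gives
$$ \|S_\theta-S\|_{L^2}\leq C_f\|H_\theta-H\|_{L^2}, $$
with $C_f$ independent of $\theta$. The boundary values of $H\in W^{1,2}(\Delta)$ lie in $W^{1/2,2}(\partial\Delta)$, that is, $\int_{-\pi}^{\pi}\|H_\theta-H\|_{L^2}^2\,\theta^{-2}d\theta<\infty$. So the same holds for $S$. Writing $S=\sum S_kz^k$, this means $\sum k|S_k|^2<\infty$, which is (2).

For (3), note that $SS^{\ast}=H^{-1}$ almost everywhere on $\partial\Delta$, and that $|S^{\ast}v|^2$ is bounded and subharmonic for each $v\in\CC^n$. Hence $SS^{\ast}\leq P$ on $\Delta$, where $P$ is the harmonic extension of $H^{-1}|_{\partial\Delta}$. Thus $\tr(S^{\ast}HS)\leq\tr(HP)$. The right-hand side is continuous on $\overline\Delta$ and equals $n$ on $\partial\Delta$.
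\end{proof}

We now come to the main estimate.

\begin{lemma}\label{lemma4}
There is a constant $C>0$, depending only on $M$ and $\Omega$, with the following property. Let $f:\Delta\to M$ be a holomorphic map of finite area that has the least area among all holomorphic discs with the same value and the same derivative at $0$. Suppose that
\begin{equation}\label{eq:tail}
\limsup_{\varepsilon\to0^+}\frac{A(f)-A_{e^{-\varepsilon}}(f)}{\varepsilon}\leq\lambda<\infty.
\end{equation}
Then $A(f)\leq2n+C\sqrt\lambda$.
\end{lemma}

\begin{proof}
{\em Step 1: regularity.} Let $\delta=1-|z|$ be small. By \eqref{eq:tail}, the area of $f$ on the disc of radius $\delta$ about $z$ is $O(\delta)$. The mean value inequality for holomorphic curves of small area \cite[Lemma 4.3.1]{MS} bounds $\delta^2|f'(z)|^2$ by a constant times this area. So $|f'(z)|=O(\delta^{-1/2})$, and $f$ extends continuously to $\overline\Delta$. Using \eqref{eq:tail} once more, the integral of $|f'|^3$ over $\{2^{-j-1}<1-|z|<2^{-j}\}$ is $O(2^{j/2}2^{-j})$. This is summable in $j$, so $f$ is of class $W^{1,3}$.

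Take $e$, $H$, and $S$ from Lemma~\ref{lemma3}, and define holomorphic sections by
$$ (N_1,\ldots,N_n)=z^2\,eS. $$

{\em Step 2: the second variation.} We claim that $q(N_j)$ is integrable and
\begin{equation}\label{eq:stable}
\int_\Delta q(N_j)\,dS\geq0,\qquad 1\leq j\leq n.
\end{equation}
By a theorem of Forstneri\v{c} \cite[Theorem 1.1]{Forst}, the holomorphic discs of class $W^{1,3}$ in $M$ form a complex Banach manifold. Its tangent space at $f$ consists of the holomorphic $W^{1,3}$ sections of $f^{\ast}T^{1,0}M$. The map sending a disc to its $1$-jet at $0$ is holomorphic. It is a submersion at $f$, as one sees from the sections $e(v+zw)$ with $v,w\in\CC^n$.

Consequently, every holomorphic $W^{1,3}$ section $N$ that vanishes to second order at $0$ is tangent to a holomorphic family $f_t$ of discs with $f_0=f$ and with fixed $1$-jet at $0$. In local coordinates on $M$, this family is a holomorphic function of $t$ with values in $W^{1,3}$. So we may differentiate $A(f_t)$ twice under the integral sign. Since $A(f_t)$ has a minimum at $t=0$, Lemma~\ref{lemma2} gives $\int_\Delta q(N)\,dS\geq0$.

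This applies to the columns of $z^2e(z)S(rz)$ for $r<1$. As $r\to1$, the matrices $S(rz)$ converge to $S$ in $W^{1,2}(\Delta)$, and also pointwise and boundedly. Since $f'$ and $\nabla^h_ze$ are in $L^2$, the corresponding functions $q$ converge in $L^1$. This proves \eqref{eq:stable}.

{\em Step 3: the trace.} Put
$$ {\mathcal I}(r)=\frac1\pi\sum_j\int_{|z|<r}q(N_j)\,dS,\qquad u=\sum_j|N_j|^2,\qquad w=\log\det(S^{\ast}HS). $$
The constants $C_1$, $C_2$ below depend only on $n$, $\sup|T|$, and $\sup|\zeta|$. For $r$ close to $1$ we have $u\leq2n$ on $|z|=r$. So \eqref{eq:div} and \eqref{eq:green} give
\begin{equation}\label{eq:a}
{\mathcal I}(r)\leq\frac r2\,\frac d{dr}[u]_r+C_1r\,[\,|f'|\,]_r.
\end{equation}
Since $eS$ is a holomorphic frame, $f^{\ast}\rho=-2w_{z\bar z}\,dS$. By \eqref{eq:green}, \eqref{eq:two}, and Stokes' theorem,
\begin{equation}\label{eq:b}
\frac r2\,\frac d{dr}[w]_r=-\frac1{2\pi}\int_{|z|<r}f^{\ast}\rho\leq-A_r(f)+C_2r\,[\,|f'|\,]_r.
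\end{equation}
For $z\neq0$, the Gram matrix of $N_1,\ldots,N_n$ has trace $u$, and the logarithm of its determinant is $w+4n\log|z|$. Applying $x\geq1+\log x$ to its eigenvalues, we get
$$ v:=u-n-w-4n\log|z|\geq0. $$
Moreover $[v]_r\to0$ as $r\to1$, by Lemma~\ref{lemma3}(1) and bounded convergence. With $C=C_1+C_2+1$, the inequalities \eqref{eq:a} and \eqref{eq:b} give
$$ {\mathcal I}(r)+A_r(f)\leq2n+\frac r2\,\frac d{dr}[v]_r+Cr\,[\,|f'|\,]_r. $$
Integrate this against $dr/r$ over $(e^{-\varepsilon},1)$. The term containing $v$ contributes $-\frac12[v]_{e^{-\varepsilon}}\leq0$. By the Cauchy--Schwarz inequality,
$$ \Big(\int_{e^{-\varepsilon}}^1[\,|f'|\,]_r\,dr\Big)^2\leq\varepsilon\int_{e^{-\varepsilon}}^1[\,|f'|^2\,]_r\,r\,dr=\frac\varepsilon2\big(A(f)-A_{e^{-\varepsilon}}(f)\big). $$
Now divide by $\varepsilon$ and let $\varepsilon\to0$. We obtain ${\mathcal I}(1)+A(f)\leq2n+C\sqrt\lambda$. Since ${\mathcal I}(1)\geq0$ by \eqref{eq:stable}, the lemma follows.
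\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{prop3}.}]
Every compact curve in $M$ has positive degree, since $\Omega$ restricts to a positive form on it. Hence $K_M$ is not ample. By Theorem~\ref{thm5}, there is a holomorphic map $\phi:\CC\to M$ with $\phi'(0)\neq0$. For $s\in{\mathbb R}$, define
$$ \alpha(s)=\inf\{A(f)\mid f:\Delta\to M\ \mbox{holomorphic},\ |f'(0)|\geq e^s\}. $$
This function is nondecreasing. The discs $z\mapsto\phi(kz)$ show that it is finite everywhere.

Suppose that $M$ contains no rational curve. Then for any sequence of discs of bounded area, the derivatives are locally uniformly bounded on $\Delta$. Otherwise Brody's rescaling would produce a nonconstant holomorphic map $\CC\to M$ of finite area, and this would extend to $\PP^1$ by the removal of singularities \cite[Theorem 4.1.2]{MS}. It follows that $\alpha(s)\to\infty$ as $s\to\infty$. By the Arzel\`a--Ascoli theorem and Fatou's lemma, it also follows that each infimum $\alpha(s)$ is attained.

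Let $s$ be a point where $\alpha$ is differentiable, and let $f$ attain $\alpha(s)$. The disc $z\mapsto f(e^{-\varepsilon}z)$ competes in the definition of $\alpha(s-\varepsilon)$, so
$$ A(f)-A_{e^{-\varepsilon}}(f)\leq\alpha(s)-\alpha(s-\varepsilon). $$
Thus Lemma~\ref{lemma4} applies with $\lambda=\alpha'(s)$, and
$$ \alpha(s)\leq2n+C\sqrt{\alpha'(s)}\qquad\mbox{for almost every } s. $$
Choose $s_0$ with $\alpha(s_0)\geq4n$. Then $\alpha'\geq\alpha^2/(4C^2)$ almost everywhere on $(s_0,\infty)$. Since $-1/\alpha$ is nondecreasing there, for every $s>s_0$ we have
$$ \frac1{\alpha(s_0)}\geq\frac1{\alpha(s_0)}-\frac1{\alpha(s)}\geq\int_{s_0}^s\frac{\alpha'}{\alpha^2}\geq\frac{s-s_0}{4C^2}. $$
This is absurd for large $s$, so $M$ contains a rational curve.
\end{proof}

\vspace{0.3cm}

\section{Projectivity and classification}\label{sec:classification}

Until the end of the proof of Theorem~\ref{thm4}, $M^n$ is a compact complex manifold such that $c_1(M)$ is a taming class, and $\Omega$, $\omega$ are as in Section~\ref{sec:curves}. Subvarieties are compact, reduced, and irreducible.

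\begin{lemma}\label{lemma5}
The line bundle $K_M^{-1}$ is ample on every Moishezon subvariety of $M$.
\end{lemma}

\begin{proof}
The forms $(1-t)\omega+t\Omega$, $0\leq t\leq1$, are all positive on complex lines. So they are nondegenerate on every complex subspace of a tangent space. By continuity in $t$, the form $\Omega^k$ is a positive volume form on every complex subspace of dimension $k$. Hence $(-K_M)^k\cdot Z>0$ for every subvariety $Z$ of dimension $k>0$. The lemma now follows from the Nakai--Moishezon criterion, which holds on complete algebraic spaces and thus on Moishezon spaces \cite[Theorem 3.11]{Kollar}.
\end{proof}

\begin{lemma}\label{lemma6}
If every point of $M$ lies on a Moishezon subvariety of dimension $n-1$, then $M$ is Moishezon.
\end{lemma}

\begin{proof}
Take an algebraic reduction of $M$. It consists of a modification $\mu:M'\to M$ with $M'$ smooth and a surjective holomorphic map $\pi:M'\to B$ with connected fibers onto a projective manifold, such that all meromorphic functions on $M'$ come from $B$. By the theorem of Fischer and Forster \cite{FF}, only finitely many irreducible hypersurfaces of $M'$ are mapped onto $B$.

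Put $L=\mu^{\ast}K_M^{-1}$. Choose a point $x\in M'$ outside these hypersurfaces and outside the exceptional set of $\mu$. We also require that $b=\pi(x)$ be a regular value of $\pi$, and that the fiber of $\pi_{\ast}L^k$ at $b$ be $H^0(F,L^k|_F)$ for all $k\geq1$, where $F=\pi^{-1}(b)$. These conditions exclude only countably many proper analytic subsets.

Let $Z$ be a Moishezon hypersurface through $\mu(x)$, and let $Z'$ be its strict transform. Then $x\in Z'$, so $\pi(Z')\neq B$. Over the regular values of $\pi$, the set $\pi^{-1}(\pi(Z'))$ is an irreducible proper analytic subset that contains the hypersurface $Z'$. So the two coincide there, and $F\subset Z'$. By Lemma~\ref{lemma5}, $K_M^{-1}$ is ample on $\mu(F)\subset Z$.

Suppose that $\dim F>0$. Since $\mu$ is injective near $x$, some power $L^k|_F$ has two sections with nonconstant ratio. For a sufficiently ample line bundle $L_B$ on $B$, the coherent sheaf $\pi_{\ast}L^k\otimes L_B$ is globally generated. So these two sections extend to sections of $L^k\otimes\pi^{\ast}L_B$. Their ratio is a meromorphic function on $M'$ that does not come from $B$, a contradiction. Hence $\dim B=n$.
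\end{proof}

By Proposition~\ref{prop3}, $M$ contains rational curves. Their degrees are positive integers; let $\ell$ be the smallest one. Let ${\mathcal H}$ be the reduced complex space of holomorphic maps $f:\PP^1\to M$ with $\deg f^{\ast}T^{1,0}M=\ell$; see \cite{Douady}. We recall its standard properties.

Near a point $f$, the space ${\mathcal H}$ is the zero set of a holomorphic map from a neighborhood of $0$ in $H^0(f^{\ast}T^{1,0}M)$ to $H^1(f^{\ast}T^{1,0}M)$. By the Riemann--Roch theorem, all its components have dimension at least $\ell+n$. By the minimality of $\ell$, each $f\in{\mathcal H}$ is generically injective. The group $G=\mathrm{Aut}(\PP^1)$ therefore acts freely and properly, and ${\mathcal H}$ is a holomorphic principal bundle over a complex space ${\mathcal H}/G$. Local slices are obtained by requiring three points to map into three local hypersurfaces transverse to the curve.

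All maps in ${\mathcal H}$ have $\Omega$-area $2\pi\ell$, which is the least area of a nonconstant holomorphic sphere. So no bubbling can occur, and ${\mathcal H}/G$ is compact by Gromov's compactness theorem \cite[Chapter 5]{MS}.

Let $G_\infty\subset G$ be the stabilizer of $\infty$, and consider
$$ U={\mathcal H}/G_\infty,\qquad \mathrm{ev}:U\to M,\quad[f]\mapsto f(\infty). $$
Then $U$ is compact, and all its components have dimension at least $\ell+n-2$. The next lemma is the analytic form of Mori's bend-and-break argument; compare Campana \cite{Campana}.

\begin{lemma}\label{lemma7}
Let $V$ be an irreducible component of a fiber $\mathrm{ev}^{-1}(x)$. Then the curves parametrized by $V$ sweep out a Moishezon subvariety of dimension $\dim V+1$.
\end{lemma}

\begin{proof}
Let ${\mathcal H}_V\subset{\mathcal H}$ be the preimage of $V$, and let $P={\mathcal H}_V\times_{G_\infty}\PP^1$. Since $G_\infty$ lifts to $GL(2,\CC)$, the space $P$ is the projectivization of a vector bundle of rank two over $V$. The map $\epsilon:P\to M$, $[f,z]\mapsto f(z)$, contracts the section $\Sigma=\{z=\infty\}$ to the point $x$.

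We claim that $\epsilon^{-1}(y)$ is finite for $y\neq x$. This fiber is the quotient of $\{f\in{\mathcal H}_V\mid f(0)=y\}$ by the dilation group $\CC^{\ast}$. Let $Y$ be an irreducible component of the fiber, and let $\widetilde Y$ be the $\CC^{\ast}$-bundle over it. Fix coordinates centered at $x$ and at $y$. The Taylor coefficients of $f$ at $\infty$ and at $0$ are holomorphic functions on $\widetilde Y$. Choose a coefficient $\psi$ at $\infty$, of order $b\geq1$, that does not vanish identically.

If $\varphi$ is any coefficient at $0$, of order $a\geq1$, then $\varphi^b\psi^a$ is invariant under $\CC^{\ast}$. It descends to the compact variety $Y$ and is therefore constant. So every $\varphi$ is constant on each connected component of $\{\psi=1\}\subset\widetilde Y$. A map is determined by its Taylor series at $0$, so these components are points. But $\{\psi=1\}$ is nonempty and has dimension $\dim Y$. This proves the claim.

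Thus $Z=\epsilon(P)$ is a subvariety of dimension $\dim V+1$. In the Stein factorization $P\to Z_1\to Z$, the first map is a modification, and it sends $\Sigma$ to a point. By Hironaka's Chow lemma \cite{Hironaka}, there is a modification $P_1\to P$ such that the composite $P_1\to Z_1$ is a projective morphism. The preimage of $\Sigma$ in $P_1$ lies in a fiber of this morphism, so it is projective. Hence $V\cong\Sigma$ is Moishezon. So are the projective bundle $P$ and its image $Z$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm4}.}]
Every irreducible component $V$ of a nonempty fiber of $\mathrm{ev}$ has dimension at least $\ell-2$. By Lemma~\ref{lemma7} it has dimension at most $n-1$. Hence $\ell\leq n+1$, which is the first assertion.

Now assume that $\ell\geq n$. If some $V$ has dimension $n-1$, then $M$ is Moishezon by Lemma~\ref{lemma7}. Otherwise every $V$ has dimension exactly $n-2$. Since $U$ is compact and $\dim U\geq2n-2$, the map $\mathrm{ev}$ is then surjective. By Lemma~\ref{lemma7}, every point of $M$ lies on a Moishezon hypersurface, and $M$ is Moishezon by Lemma~\ref{lemma6}.

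In either case, Lemma~\ref{lemma5} shows that $M$ is a Fano manifold. The theorem of Dedieu and H\"oring \cite{DH} states that a Fano manifold of dimension $n$ on which every rational curve has anticanonical degree at least $n$ is isomorphic to $\PP^n$ or $Q^n$. This finishes the proof.
\end{proof}

It remains to exclude the quadric in Theorem~\ref{thm1}. Degrees cannot do this, since a line in $Q^n$ has degree exactly $n$. The holomorphic splitting type of the tangent bundle along a line is of no use either, because our connection induces a different holomorphic structure. We use the second Chern class instead.

\begin{lemma}\label{lemma8}
For $n\geq2$, the smooth complex vector bundle $T^{1,0}Q^n$ admits no positive unitary connection, for any Hermitian metric on it.
\end{lemma}

\begin{proof}
Suppose that $D$ is such a connection. Give $E=T^{1,0}Q^n\otimes{\mathcal O}(-1)$ the tensor product of $D$ with a Chern connection on ${\mathcal O}(-1)$. On a line in $Q^n$, Lemma~\ref{lemma1} shows that $D^{0,1}$ has a splitting type $(a_1,\ldots,a_n)$ with all $a_i\geq1$. Since $\sum a_i=n$, all $a_i$ equal $1$. So the holomorphic structure induced on $E$ over each line is trivial.

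Take a smooth linear section $Q^2\cong\PP^1\times\PP^1$ of $Q^n$, and let $p:Q^2\to\PP^1$ be one of its rulings. The $(0,1)$-parts of the connection along the fibers of $p$ form a smooth family of elliptic operators. Their kernels have constant dimension $n$, so they form a smooth vector bundle $W$ over $\PP^1$. The evaluation map $p^{\ast}W\to E|_{Q^2}$ is an isomorphism. Therefore $c_2(E|_{Q^2})=p^{\ast}c_2(W)=0$.

Let $\eta$ be the hyperplane class. The Euler sequence of $\PP^{n+1}$ and the normal sequence of $Q^n$, both twisted by ${\mathcal O}(-1)$, give
$$ c(E)=\frac1{(1-\eta)(1+\eta)}=1+\eta^2+\cdots. $$
Hence $\int_{Q^2}c_2(E)=2$, a contradiction.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm1} and Corollary \ref{cor2}.}]
By Proposition~\ref{prop1}, the bundle $T^{1,0}M$ carries a positive unitary connection, $c_1(M)$ is a taming class, and every rational curve has degree at least $n$. By Theorem~\ref{thm4}, $M$ is biholomorphic to $\PP^n$ or $Q^n$. Lemma~\ref{lemma8} rules out $Q^n$. The corollary follows because the connections named in it are admissible.
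\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm3}.}]
Since the $\ast$-Ricci curvature is positive, $c_1(M)$ is a taming class by Proposition~\ref{prop1}. By Proposition~\ref{prop2} with $k=n-2$, every rational curve has degree at least $n$. So $M$ is $\PP^n$ or $Q^n$ by Theorem~\ref{thm4}. In the positive definite case we may take $k=n-1$. Then every rational curve has degree at least $n+1$, which excludes the quadric.
\end{proof}

\begin{remark}
Apart from Lemma~\ref{lemma8}, the proof of Theorem~\ref{thm1} uses only the rank and the first Chern class of the bundle that carries the positive connection. Suppose that a compact complex manifold $M^n$ has a smooth complex vector bundle $E$ of rank at least $n$, with $c_1(E)=c_1(M)$ in real cohomology, that admits a positive unitary connection. Then Lemma~\ref{lemma1} and Theorem~\ref{thm4} show that $M$ is $\PP^n$ or $Q^n$. The quadric does occur here, with $E={\mathcal O}(1)^{\oplus n}$. For ample holomorphic bundles this is a known answer to a question of Mukai; see \cite{Fujita,Peternell}.
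\end{remark}

\vspace{0.3cm}

\end{document}
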